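\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\Ad}{\op{Ad}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ba}{\backslash}
\newcommand{\br}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sa}{\mathsf a}
\newcommand{\pc}{P^\circ}
\newcommand{\dg}{D_\Gamma^\star}
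\newcommand{\yg}{\mathfrak Y_\Gamma}
\newcommand{\mbr}{m_\psi^{\op{BR}}}

\begin{document}

\title[Unipotent ergodicity and horospherical measures]{Unipotent ergodicity and new horospherical measures on Anosov homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense subgroup of a connected semisimple real algebraic group $G$, Anosov with respect to a minimal parabolic subgroup $P=MAN$. We prove an analogue of Moore's ergodicity theorem for the Burger-Roblin measures of $\Ga\ba G$: on each $\pc$-minimal subset, a connected subgroup $U<N$ is ergodic unless almost all of its orbits diverge. Ergodicity holds when the growth indicator exceeds a weighted codimension of $U$, and this threshold is sharp for every horospherical subgroup. As a consequence we obtain continuous families of $N$-invariant ergodic Radon measures, attached to elements of the Weyl group, which give no mass to the $P$-minimal set or to any $N$-orbit. Thus the Burger-Roblin classification can fail on $\Ga\ba G$ in higher rank. We show that it holds for Hitchin subgroups, on the whole space and for all horospherical subgroups.
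\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a connected semisimple real algebraic group $G$, a minimal parabolic subgroup $P=MAN$, and a Zariski dense discrete subgroup $\Ga<G$. Put $X=\Ga\ba G$. For lattices, Moore's theorem \cite{Mo} tells which subgroups of $N$ are ergodic for the Haar measure, and Dani's theorem \cite{Da} lists the ergodic invariant measures of $N$. This paper concerns the counterparts of these two theorems for Anosov subgroups.

Throughout, $\Ga$ is \emph{Anosov} with respect to $P$ (\cite{La}, \cite{GW}, \cite{KLP}). This means that $\Ga$ is word hyperbolic and that $\partial\Ga$ embeds equivariantly in $\F=G/P$, with distinct points going to points in general position. The image is the limit set $\La$. The unique $P$-minimal subset
$$\E=\{[g]\in X: gP\in\La\}$$
is a finite disjoint union of minimal sets for the identity component $\pc$ of $P$ \cite{GR}. We write $\yg$ for the collection of these sets.

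Let $\fa=\op{Lie}A$, let $\mathcal L\subset\fa^+$ be the limit cone of $\Ga$, and let $\psi_\Ga$ be the growth indicator. The linear forms $\psi\ge\psi_\Ga$ that agree with $\psi_\Ga$ at an interior point of $\mathcal L$ make up a set $\dg\simeq\br^{\op{rank}G-1}$. Each $\psi\in\dg$ determines a unique unit vector $\sv_\psi\in\op{int}\mathcal L$ with $\psi(\sv_\psi)=\psi_\Ga(\sv_\psi)$. It also determines an $N$-invariant Radon measure $\mbr$ on $\E$, the Burger-Roblin measure \cite{ELO}.

Lee and Oh proved that $\mbr|_{\E_0}$ is $N$-ergodic for every $\E_0\in\yg$ (\cite{LO1}, \cite[Thm.~1.1]{LO2}). After partial results in \cite{LO2} and \cite{LLLO}, Choi and Kim showed that every $N$-invariant ergodic Radon measure \emph{on $\E$} is a multiple of one of these \cite[Thm.~1.6]{CK}. In rank one this is due to Burger, Roblin and Winter (\cite{Bu}, \cite{Ro}, \cite{Wi}). There the $N$-orbits outside $\E$ are closed, so the classification covers all of $X$. In higher rank two questions remain.
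\begin{itemize}
\item Which subgroups of $N$ are ergodic for $\mbr|_{\E_0}$?
\item Are there ergodic measures for $N$ outside $\E$, other than those on closed orbits?
\end{itemize}
For $G=\op{SO}^\circ(d,1)$, the first question was studied by Mohammadi and Oh \cite{MO}, Maucourant and Schapira \cite{MS}, and Dufloux \cite{Du}. A subgroup $U<N$ is ergodic if the critical exponent is larger than its codimension, and dissipative if it is smaller. Those proofs use Marstrand's projection theorem, which applies because $M$ rotates $N$. No such symmetry is available in general, as $M$ may be finite. The second question is left open in \cite{CK}, where it is noted that the rank one picture does not seem to persist.

Call an orbit $xU$ \emph{divergent} if the map $h\mapsto xh$ from $U$ to $X$ is proper. Such an orbit is closed. Our main theorem is the following dichotomy.

\begin{theorem}\label{main}
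Let $\psi\in\dg$ and $\E_0\in\yg$. For any connected closed subgroup $U<N$, exactly one of the following holds:
\begin{enumerate}
\item $\mbr|_{\E_0}$ is $U$-ergodic;
\item $xU$ is divergent for $\mbr$-almost all $x\in\E_0$.
\end{enumerate}
\end{theorem}

To decide between the two cases, we weight the codimension of $U$ by the roots. For $v\in\fa$, the subspaces $\Ad(\exp(-tv))\fu$ of $\fn$ converge as $t\to+\infty$ to an $\op{ad}v$-invariant subspace $\fu_v$. Set
$$\chi_U(v):=\op{tr}(\op{ad}v\,|\,\fn/\fu_v).$$
If $A$ normalizes $U$, then $\chi_U$ is the sum of the roots occurring in $\fn/\fu$, counted with multiplicity.

\begin{theorem}\label{threshold}
Let $\psi\in\dg$, and let $U<N$ be a connected closed subgroup.
\begin{enumerate}
\item If $\psi_\Ga(\sv_\psi)>\chi_U(\sv_\psi)$, then $\mbr=\sum_{\E_0\in\yg}\mbr|_{\E_0}$ is a $U$-ergodic decomposition. In particular, almost every $U$-orbit in $\E_0$ is dense in $\E_0$.
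\item If $\psi_\Ga(\sv_\psi)<\chi_U(\sv_\psi)$ and $U$ is normal in $P$, then $\mbr$-almost every $U$-orbit is divergent.
\end{enumerate}
\end{theorem}

Let $\Pi\subset\Sigma^+$ denote the simple and the positive roots. Every horospherical subgroup of $G$ is conjugate to the unipotent radical $N_\theta$ of a standard parabolic subgroup, where $\theta\subset\Pi$ and $N_\Pi=N$. Both parts of Theorem \ref{threshold} apply to $N_\theta$, and $\chi_{N_\theta}$ is the sum of the positive roots in the span of $\Pi-\theta$.

\medskip

We turn to the second question. Let $\rho$ be the half sum of the positive roots and $W$ the Weyl group, with representatives in a maximal compact subgroup. For $w\in W$ put
$$N_w=N\cap wNw^{-1},\qquad \Sigma_w=\{\alpha\in\Sigma^+:w^{-1}\alpha\notin\Sigma^+\}.$$
Given $\E_0\in\yg$, define an $N$-invariant Borel measure on $X$ by
\begin{equation}\label{twist}
m_{\psi,w}(\varphi):=\int_{N_{w^{-1}}\ba N}\int_{\E_0}\varphi(xwn)\,d\mbr(x)\,dn .
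\end{equation}

\begin{theorem}\label{new}
Suppose that $w\ne e$ and that $\psi\in\dg$ satisfies
\begin{equation}\label{cond}
\psi_\Ga(\sv_\psi)>(\rho-w\rho)(\sv_\psi)\quad\text{and}\quad\langle\psi-\rho,\alpha\rangle<0\ \text{ for all }\alpha\in\Sigma_w .
\end{equation}
Then $m_{\psi,w}$ is an $N$-invariant, ergodic and $\pc$-quasi-invariant Radon measure which gives zero mass to $\E$ and to every $N$-orbit. For fixed $w$, distinct $\psi$ give mutually singular measures.
\end{theorem}

The conditions \eqref{cond} are open in $\psi$, and they do occur. Let $\iota:\op{SL}_2(\br)\to\op{SL}_{2k+1}(\br)$, $k\geq 1$, be the sum of the irreducible representations of dimensions $k$ and $k+1$. For $k=1$, the deformations below include those studied by Barbot \cite{Ba}.

\begin{cor}\label{example}
Let $\Ga_0<\op{SL}_2(\br)$ be torsion-free and convex cocompact, with critical exponent larger than $1/2$. Let $\Ga$ be any Zariski dense, sufficiently small deformation of $\iota(\Ga_0)$. Then for each simple reflection $w$, \eqref{cond} holds on a non-empty open subset of $\dg$. Hence $X$ carries a $(2k-1)$-parameter family of $N$-invariant ergodic Radon measures that are neither Burger-Roblin measures on $\E$ nor measures on closed orbits.
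\end{cor}

Hitchin subgroups behave in the opposite way. For them the theorem of Choi and Kim can be completed to a classification on all of $X$, and for all horospherical subgroups.

\begin{theorem}\label{hitchin}
Let $\Ga<\op{PSL}_d(\br)$ be a Zariski dense Hitchin subgroup or, more generally, let $\Ga<G$ have generic triples (Definition \ref{generic}). Let $m$ be an $N_\theta$-invariant ergodic Radon measure on $\Ga\ba G$. Then either $m$ is carried by a single closed $N_\theta$-orbit, or $N_\theta=N$ and $m$ is a multiple of $\mbr|_{\E_0}$ for some $\psi\in\dg$ and $\E_0\in\yg$.
\end{theorem}

We do not treat the case of equality in Theorem \ref{threshold}, where both recurrence and divergence occur (see \cite{Du} and Remark \ref{equal}). We prove part (2) of that theorem only for normal subgroups of $P$. For a general Anosov subgroup, we do not claim that the measures \eqref{twist} exhaust the ergodic measures outside $\E$.

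\subsection*{On the proofs}
Suppose that an orbit $xU$ comes back to a Lusin set after a long time. We perturb $x$ at a scale adapted to this return, so that the two orbits drift apart by a bounded amount. This produces extra invariance of the $U$-invariant functions. The drift goes back to Ratner \cite{Ra} and was used in infinite measure in \cite{MO}. The use of density points at both ends of a return is in the spirit of Sullivan \cite{Su}. Since the scale is chosen after the return, no control on return times is needed.

In section \ref{sec.P} we perturb inside $\pc$, and an extremal argument reduces Theorem \ref{main} to normal subgroups of $P$. For such a subgroup, perturbations inside $P$ give nothing. In section \ref{sec.L} we therefore move $x$ along the limit set. Antipodality makes the resulting drift non-degenerate, and this replaces the projection theorem. Theorem \ref{threshold}(1) then needs only a volume count. Theorem \ref{threshold}(2) comes from the way $A$ rescales ergodic integrals, a familiar theme in infinite ergodic theory \cite{Aa}. Finally, \eqref{twist} is a standard intertwining integral, whose convergence is governed by the Gindikin-Karpelevich theorem.

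\section{Preliminaries}

Choose a maximal compact subgroup $K$ with $G=KAN=KA^+K$, where $A^+=\exp\fa^+$. The group $N$ corresponds to the positive roots, and $N^+$ denotes the opposite group. Thus for $a\in A^+$, the map $n\mapsto a^{-1}na$ contracts $N$ and the map $z\mapsto aza^{-1}$ contracts $N^+$. With $w_0\in W$ the longest element, put $g^+=gP$ and $g^-=gw_0P$. Two points of $\F$ are in general position if they are of the form $g^+,g^-$. The Cartan projection $\mu$ and the Iwasawa cocycle $\sigma$ are defined by
$$g\in K\exp(\mu(g))K,\qquad gk\in K\exp(\sigma(g,k^+))N\quad(k\in K).$$
A sequence in $A^+$ tends to infinity \emph{regularly} if all simple roots tend to infinity along it. We give $X$ the distance $d$ induced by a left invariant Riemannian metric on $G$, and fix $x_0\in X$.

Connected subgroups of $N$ correspond to subalgebras of $\fn$. Their intersections, and their normalizers in $N$, are connected. If $H\subsetneq V$ are two such groups, then $H$ is strictly smaller than its normalizer in $V$, and $H[V,V]\neq V$.

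\subsection{Burger-Roblin measures}
Fix $\psi\in\dg$ and write $\sv=\sv_\psi$. The Patterson-Sullivan measure $\nu$ of $\psi$ (\cite{Qu}, \cite{LO1}) is a non-atomic probability measure with support $\La$ such that
$$\nu(\ga E)=\int_Ee^{-\psi(\sigma(\ga,\xi))}\,d\nu(\xi)\quad\text{for all }\ga\in\Ga.$$
Lifting $\nu$ to an $M$-invariant measure on $K$, the measure $\mbr$ is induced from
\begin{equation}\label{br}
d\tilde m(kan)=e^{\psi(\log a)}\,d\nu(k)\,da\,dn .
\end{equation}
It is $NM$-invariant, and
\begin{equation}\label{scale}
\mbr(Ea)=e^{(\psi-2\rho)(\log a)}\mbr(E),\qquad \mbr\{x:d(x,x_0)\le r\}\le Ce^{Cr}.
\end{equation}
Each $\E_0\in\yg$ satisfies $\E_0M=\E$. Hence the lift of $\mbr|_{\E_0}$ to $G$ projects, under $g\mapsto g^+$, to the measure class of $\nu$.

\subsection{Anosov subgroups}
We identify $\partial\Ga$ with $\La$ and fix a word metric on $\Ga$, with Gromov product $(\cdot|\cdot)$ based at $e$. For $\xi\in\La$ choose, in a Borel way, a geodesic ray $\ga_t=\ga_t(\xi)$, $t=0,1,\dots$, from $e$ to $\xi$. Put $\mu_t=\mu(\ga_t)$ and $a_t=\exp\mu_t$. We use the following standard facts; see \cite{KLP} and \cite[\S\S2, 4, 5]{LO1}, and \cite{Sa}, \cite{PS} for (A4).

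\begin{enumerate}
\item[(A1)] Let $y_j\to y$ in $G$, and let $b_j\to\infty$ regularly in $A^+$. If $\tau_j\in\Ga$ stays at bounded distance from $y_jb_j^{-1}$, then $y^-\in\La$ and $\tau_j\to y^-$.
\item[(A2)] There is $c>0$ such that $\|\mu_{t+1}-\mu_t\|\le c^{-1}$ and $\alpha(\mu_{t+s}-\mu_t)\ge cs-c^{-1}$ for all $\xi\in\La$, $\alpha\in\Pi$ and $s,t\geq0$. The elements $\ga_t(g^+)^{-1}g\,a_t(g^+)$ stay bounded when $t\ge0$ and $g$ ranges over a bounded set with $g^+\in\La$.
\item[(A3)] If $\tau_j\in\Ga$, $\tau_j^{-1}\to\eta\in\La$, and $\xi_j\in\F$ converges to a point in general position with $\eta$, then $\sigma(\tau_j,\xi_j)=\mu(\tau_j)+O(1)$.
\item[(A4)] We have $\psi>\psi_\Ga$ on $\fa^+-\br_{\geq0}\sv_\psi$, and $\sv_\psi$ is continuous in $\psi$. If a linear form $\phi$ is positive on $\mathcal L-\{0\}$, and $\delta_\phi$ is the abscissa of convergence of $\sum_\ga e^{-s\phi(\mu(\ga))}$, then $\delta_\phi\phi\in\dg$.
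\end{enumerate}
Moreover, $\La$ is $\Ga$-minimal and Zariski dense in $\F$ \cite{Ben}. Any non-empty open subset of $\La$ is therefore Zariski dense, because finitely many of its translates cover $\La$.

Put $\La_R(\ga)=\{\eta\in\La:(\eta|\ga^{-1})\le R\}$, so that $O_R(\ga)=\ga\La_R(\ga)$ is the usual shadow of $\ga$. By (A3),
\begin{equation}\label{dist}
\nu(\ga E)\asymp_R e^{-\psi(\mu(\ga))}\nu(E)\quad\text{for all Borel }E\subset\La_R(\ga).
\end{equation}
For large $R$ we have $\nu(\La_R(\ga))\geq1/2$, so $\nu(O_R(\ga))\asymp_Re^{-\psi(\mu(\ga))}$, and also $\xi\in O_R(\ga_t(\xi))$. In view of (A2), $\nu$ is doubling for a visual metric on $\partial\Ga$.

\begin{lemma}\label{lln}
\begin{enumerate}
\item For $\nu$-almost all $\xi$, we have $\mu_t/\|\mu_t\|\to\sv$.
\item There is $C>0$ such that $\nu\{\xi:\ga_t(\xi)^{-1}\xi\in E\}\le C\nu(E)$ for all $t\geq 0$ and all Borel $E\subset\La$.
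\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal C$ be an open cone containing $\sv$. By (A4) and the definition of $\psi_\Ga$, the sum of $e^{-\psi(\mu(\ga))}$ over $\mu(\ga)\notin\mathcal C$ is finite. So (1) follows from the Borel-Cantelli lemma applied to shadows. By \eqref{dist}, the measure in (2) is at most a constant times $\nu(E)\sum_{|\ga|=t}\nu(O_R(\ga))$, and the shadows in this sum overlap with bounded multiplicity.
\end{proof}

\begin{lemma}\label{density}
Every Borel set $E\subset\La$ with $\nu(E)>0$ contains a compact set $E'$ with $\nu(E')>0$ and the following property. If $\xi_j\in E'$ and $\tau_j\in\Ga$ are such that $\tau_j^{-1}\to\eta\in\La$ and $\tau_j^{-1}\xi_j$ converges to a point other than $\eta$, then
$$\nu(Z-\tau_j^{-1}E)\to0\quad\text{for every compact }Z\subset\La-\{\eta\}.$$
\end{lemma}
\begin{proof}
By the Lebesgue differentiation theorem for doubling measures \cite[Thm.~1.8]{Hei} and Egorov's theorem, we can choose $E'$ so that the density of $E$ in small balls centered on $E'$ tends to $1$ uniformly. For some $R$ and all large $j$, the set $\La_R(\tau_j)$ contains $Z$ and $\tau_j^{-1}\xi_j$. Then $O_R(\tau_j)$ lies in a ball centered at $\xi_j$ which has comparable measure and radius tending to $0$. Now apply \eqref{dist}.
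\end{proof}

The next lemma describes the shape of a long return of an $N$-orbit.

\begin{lemma}\label{return}
Let $g^+\in\La$, and let $h_j\to\infty$ in $N$ and $\delta_j\in\Ga$ be such that $\delta_j^{-1}gh_j$ is bounded. After passing to a subsequence, there are $t_j\to\infty$ such that, along the ray to $g^+$,
$$a_{t_j}^{-1}h_ja_{t_j}\to n\in N,\qquad\ga_{t_j}^{-1}ga_{t_j}\to y\in G,$$
and $y^+$, $y^-$, $(yn)^-$ are three distinct points of $\La$.
\end{lemma}
\begin{proof}
Let $t_j$ be the least $t$ with $\|\log(a_t^{-1}h_ja_t)\|\le1$. By (A2), $t_j$ exists and tends to infinity, the elements $n_j=a_{t_j}^{-1}h_ja_{t_j}$ stay away from $e$, and $y_j=\ga_{t_j}^{-1}ga_{t_j}$ is bounded. So we may assume that $n_j\to n\ne e$ and $y_j\to y$. Clearly $y^+\in\La$. Applying (A1) to
$$\ga_{t_j}^{-1}g=y_ja_{t_j}^{-1}\quad\text{and}\quad\ga_{t_j}^{-1}\delta_j(\delta_j^{-1}gh_j)=y_jn_ja_{t_j}^{-1}$$
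gives $y^-,(yn)^-\in\La$. These two points differ since $n\ne e$, and both are in general position with $y^+$.
\end{proof}

\section{Recurrence}

For a connected subgroup $U<N$, let $\R_U$ be the set of $x\in X$ such that $xU$ is not divergent. Write $S_U\varphi(x)=\int_U\varphi(xh)\,dh$. Then $x\in\R_U$ if and only if $S_U\varphi(x)=\infty$ for some non-negative $\varphi\in C_c(X)$. The Borel set $\R_U$ is invariant under the normalizer of $U$, and it increases with $U$.

\begin{lemma}\label{poincare}
Let $m$ be a non-zero $U$-invariant Radon measure on $X$.
\begin{enumerate}
\item If $E\subset\R_U$ is Borel, then $S_U1_E(x)=\infty$ for $m$-almost all $x\in E$.
\item If $m$ is ergodic and $m(X-\R_U)>0$, then $m$ is carried by one closed $U$-orbit.
\item If $m$ is $A$-quasi-invariant, then it is not carried by one $N$-orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $E_k=\{x\in E:S_U1_E(x)\le k\}$. Since $S_U1_E$ is $U$-invariant, $S_U1_{E_k}\le k$ everywhere. For non-negative $\varphi\in C_c(X)$,
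$$\int_{E_k}S_U\varphi\,dm=\int\varphi\cdot S_U1_{E_k}\,dm<\infty .$$
Letting $\varphi$ run through a suitable countable family, we get $m(E_k)=0$.

(2) Almost every orbit is both closed and dense in the support of $m$.

(3) If $m$ were carried by $[g]N$, the countable group $g^{-1}\Ga g$ would meet $aN$ for every $a\in A$.
\end{proof}

\begin{prop}\label{count}
If $\psi(\sv)>\chi_U(\sv)$, then $\mbr(X-\R_U)=0$.
\end{prop}
\begin{proof}
Write $m=\mbr$ and $b_t=\exp(t\sv)$. By Lemma \ref{lln}(1) and (A2), $d(xb_t,x_0)=o(t)$ for almost all $x$. Suppose that $m(X-\R_U)>0$. Then there is a compact set $E$ with $m(E)>0$ on which this estimate is uniform, and such that $S_U1_E\le k$ on $E$ for some $k$. It follows that $S_U1_E\le k$ on $X$.

Let $U_t=b_t^{-1}Ub_t$, with the Haar measure given by a fixed Euclidean structure on $\fn$. By the definition of $\chi_U$, the conjugation $U\to U_t$ has Jacobian $J_t\asymp e^{t(\chi_U-2\rho)(\sv)}$. Thus $S_{U_t}1_{Eb_t}\le kJ_t$. Let $B_t\subset U_t$ be the exponential of the unit ball, whose volume does not depend on $t$. As $m$ is $N$-invariant,
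$$\op{vol}(B_t)\,m(Eb_t)=\int_X\int_{B_t}1_{Eb_t}(xh)\,dh\,dm(x)\le kJ_t\,m(Eb_tB_t).$$
By \eqref{scale}, the left side is a positive constant times $e^{t(\psi-2\rho)(\sv)}$, while $m(Eb_tB_t)\le e^{o(t)}$. Hence $\psi(\sv)\le\chi_U(\sv)$.
\end{proof}

\section{Drift along $\pc$}\label{sec.P}

In sections \ref{sec.P}--\ref{sec.sharp} we fix $\E_0\in\yg$ and put $m=\mbr|_{\E_0}$. This measure is $\pc$-quasi-invariant, and it is $N$-ergodic by \cite[Thm.~1.1]{LO2}. A subgroup of $N$ is called ergodic if it is ergodic for $m$.

For a closed subgroup $L<P$, let $\mathcal B(L)$ be the unit ball of $L^\infty(L)$ with the weak-$*$ topology. It is compact and metrizable, and $L$ acts on it continuously by $(\phi\cdot l)(l')=\phi(ll')$.

Let $H<N$ be connected. Choose a strictly $H$-invariant Borel function $f:X\to[0,1]$ that generates the $\sigma$-algebra of $H$-invariant sets modulo $m$-null sets (see \cite[Prop.~B.5]{Zi}). Define a Borel map
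$$F_L:X\to\mathcal B(L),\qquad F_L(x)(l)=f(xl).$$
It satisfies $F_L(xl)=F_L(x)\cdot l$. If $H$ is normal in $L$, then $H$ fixes every $F_L(x)$, and $L/H$ acts continuously on the closed set of $H$-fixed elements of $\mathcal B(L)$.

\begin{Def}
Let $V$ be the normalizer of $H$ in $N$, and let $H_x\supset H$ be the identity component of the stabilizer of $F_V(x)$ in $V$. We call $H$ \emph{saturated} if $H_x=H$ for $m$-almost all $x$.
\end{Def}

We write $Q(H)$ for the identity component of the normalizer of $H$ in $\pc$.

\begin{lemma}\label{poly}
Let $\mathcal V$ be a finite dimensional space of analytic maps between two Euclidean spaces. Suppose that $\phi_j\in\mathcal V$, $s_j\to0$ and $\sup_{\|Z\|\le s_j}\|\phi_j(Z)\|=1$. Then a subsequence of $Z\mapsto\phi_j(s_jZ)$ converges uniformly on the unit ball to a non-zero polynomial map.
\end{lemma}
\begin{proof}
Choose a basis $\phi^i$ of $\mathcal V$ adapted to the order of vanishing at $0$. Then the lowest order Taylor terms $p^i$, of degree $d_i$, are linearly independent. The maps $s_j^{-d_i}\phi^i(s_j\,\cdot)$ converge uniformly to $p^i$ on the unit ball. So the coordinates of $\phi_j(s_j\,\cdot)$ in this rescaled basis are bounded, and the lemma follows.
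\end{proof}

\begin{prop}\label{drift1}
Let $H$ be saturated, with normalizer $V$ in $N$. Put $B=Q(V)$ and $H'=\bigcap_{b\in B}bHb^{-1}$. Then $m(\R_H-\R_{H'})=0$.
\end{prop}
\begin{proof}
Suppose not, and write $F=F_V$. By Lusin's theorem there is a compact set $E\subset\R_H-\R_{H'}$ of positive measure on which $F$ is continuous and $H_x=H$. Let $\mathfrak b=\op{Lie}B$. By the Lebesgue density theorem on $B$, Fubini's theorem and the quasi-invariance of $m$, almost every $x\in E$ satisfies
\begin{equation}\label{leb}
\frac{\op{vol}\{Z\in\mathfrak b:\|Z\|\le s,\ x\exp Z\in E\}}{\op{vol}\{Z\in\mathfrak b:\|Z\|\le s\}}\to1\quad\text{as }s\to0 .
\end{equation}
Choose a compact set $E'\subset E$ of positive measure on which the convergence is uniform. Lemma \ref{poincare}(1) gives $x\in E'$ and $h_j\to\infty$ in $H$ with $xh_j\in E'$.

The group $H'$ is normal in $H$, since $H\subset B$. No subsequence of $h_j$ is bounded modulo $H'$, for otherwise $x\in\R_{H'}$. Hence $\log h_j\to\infty$ in $\fh/\fh'$.

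For $Y\in\fh$, define an analytic map
$$\phi_Y:\mathfrak b\to\op{Lie}(V)/\fh,\qquad\phi_Y(Z)=\Ad(\exp(-Z))Y+\fh .$$
It is linear in $Y$ and vanishes at $0$. It vanishes on a neighborhood of $0$ exactly when $Y\in\fh'$. So $\phi_j=\phi_{\log h_j}$ satisfies $\sup_{\|Z\|\le s}\|\phi_j(Z)\|\to\infty$ for each $s>0$, and there are $s_j\to0$ with $\sup_{\|Z\|\le s_j}\|\phi_j(Z)\|=1$. By Lemma \ref{poly}, we may assume that $\phi_j(s_j\,\cdot)$ converges to a polynomial $p\ne0$ with $p(0)=0$.

Let $\|Z\|<1$. Applying \eqref{leb} at both $x$ and $xh_j$, we find $Z_j\to Z$ such that $b_j=\exp(s_jZ_j)$ satisfies $xb_j\in E$ and $xh_jb_j\in E$. We have
$$F(xh_jb_j)=F(xb_j)\cdot(b_j^{-1}h_jb_j)=F(xb_j)\cdot\exp\phi_j(s_jZ_j).$$
The right side tends to $F(x)\cdot\exp p(Z)$. The left side tends to $F(x)$, because $F$ is uniformly continuous on $E$, $b_j\to e$ and $F(xh_j)=F(x)$. So the stabilizer of $F(x)$ in $V/H$ contains a connected set with more than one point. This contradicts $H_x=H$.
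\end{proof}

\begin{prop}\label{reduce}
Suppose that some connected subgroup $U<N$ is not ergodic and has $m(\R_U)>0$. Then there is a saturated subgroup $H\subsetneq N$, normal in $P$, such that $\R_H$ is conull.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the family of all such $U$. Choose $H\in\mathcal C$ with $\dim Q(H)$ maximal and, subject to this, with $\dim H$ maximal. Then $H\ne N$, and
\begin{equation}\label{max}
\text{if $H\subsetneq L\subset N$, with $L$ connected and $Q(H)\subset Q(L)$, then $L$ is ergodic.}
\end{equation}
Let $V\supsetneq H$ be the normalizer of $H$ in $N$, and put $B=Q(V)\supset Q(H)$. By \eqref{max}, $V$ is ergodic. Hence the $V$-invariant set $\R_H$ is conull.

We claim that $H$ is saturated. The map $x\mapsto\op{Lie}H_x$ is Borel, and $H_{xv}=v^{-1}H_xv$ for $v\in V$. The orbits of $V$ on the Grassmannians of $\op{Lie}V$ are locally closed. By ergodicity, almost all $H_x$ therefore lie in the $V$-conjugacy class of a single group $L\supset H$ \cite[Prop.~2.1.11]{Zi}.

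Suppose that the normalizer $V_L$ of $L$ in $V$ is not $V$. Then $V/H$ is not abelian, so $H[V,V]$ is ergodic by \eqref{max}. On the other hand, $V'=V_L[V,V]$ is a proper normal subgroup of $V$ containing $H[V,V]$. The map $x\mapsto H_x$ yields a $V$-equivariant map $X\to V_L\ba V\to V'\ba V$, defined almost everywhere. This map is $H[V,V]$-invariant, and by equivariance it is not essentially constant. This is a contradiction.

So $L$ is normal in $V$, and $H_x=L$ almost everywhere. By Fubini's theorem, $L$ fixes $f$ in $L^\infty(m)$, and hence fixes all $H$-invariant functions. Let $L_1\supset L$ be the identity component of the subgroup of $V$ that fixes all $H$-invariant functions. It is normalized by $Q(H)$ and is not ergodic. By \eqref{max}, $L_1=H$, which proves the claim.

By Proposition \ref{drift1}, the group $H'=\bigcap_{b\in B}bHb^{-1}$ belongs to $\mathcal C$. As $Q(H')\supset B$, the choice of $H$ forces $B=Q(H)$. If $V\ne N$, the normalizer of $V$ in $N$ would lie in $B$ but not in $Q(H)$. Hence $V=N$ and $Q(H)=B=\pc$. Since $\pc$ is Zariski dense in $P$, the group $H$ is normal in $P$.
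\end{proof}

\section{Drift along the limit set}\label{sec.L}

\begin{prop}[Main Proposition]\label{drift2}
Let $H\subsetneq N$ be a connected subgroup, normal in $P$, such that $\R_H$ is conull. Then $H$ is not saturated.
\end{prop}
\begin{proof}
Assume that $H$ is saturated. Let $F:G\to\mathcal B(P)$ be the lift of $F_P$. Thus $F(\ga gp)=F(g)\cdot p$ for $\ga\in\Ga$ and $p\in P$, and $H$ fixes each $F(g)$.

If a one-parameter subgroup $\{n_s\}$ of $N$ fixes $F(g)$, then by Fubini's theorem $\{b^{-1}n_sb\}$ fixes $F_N([gb])$ for almost all $b\in MA$. As $m$ is quasi-invariant under the identity component of $MA$, saturation implies that for almost all $[g]$,
\begin{equation}\label{discrete}
\text{the stabilizer of $F(g)$ in $N/H$ is discrete.}
\end{equation}

\smallskip\noindent\emph{Step 1: a return.}
Apply Lusin's theorem to the composition of $F$ with a continuous local section of $G\to\F$. By $P$-equivariance, we obtain a compact set $E\subset\La$ with $\nu(E)>0$ such that $F$ is continuous on $\{g:g^+\in E\}$. Let $E'\subset E$ be given by Lemma \ref{density}. Choose a compact set in $G$ whose image lies in $\R_H$ and has positive $m$-measure, and whose elements satisfy \eqref{discrete} and $g^+\in E'$. Lemma \ref{poincare}(1) gives an element $g$ of this set, and $h_j\to\infty$ in $H$ and $\delta_j\in\Ga$ such that
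$$g_j:=\delta_j^{-1}gh_j\to g_\infty,\qquad g_j^+\in E'.$$
Since $F(g_j)=F(g)$, we have $F(g_\infty)=F(g)$.

From now on $\ga_t$ and $a_t$ refer to the ray to $g^+$. Take $t_j$ as in Lemma \ref{return}, and put $\sa_j=a_{t_j}$ and $n_j=\sa_j^{-1}h_j\sa_j\to n$. Distinct points of $\La$ are in general position, so that lemma shows that
\begin{equation}\label{anti}
ne^-\text{ and }e^-\text{ are in general position.}
\end{equation}

\smallskip\noindent\emph{Step 2: the drift.}
For $z$ in a fixed small neighborhood of $e$ in $N^+$ and all large $j$, write
$$n_j^{-1}z=\zeta_j(z)\,b_j(z)\,q_j(z)\in N^+\cdot MA\cdot N .$$
If $z\to e$ and $j\to\infty$, then $\zeta_j(z)$ and $b_j(z)$ tend to $e$. Conjugating by $\sa_j$ gives
\begin{equation}\label{id1}
\delta_j^{-1}g\,\sa_jz\sa_j^{-1}=g_j\cdot\sa_j\zeta_j(z)\sa_j^{-1}\cdot b_j(z)\cdot\sa_jq_j(z)\sa_j^{-1}.
\end{equation}
Hence
\begin{equation}\label{id2}
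F(g\,\sa_jz\sa_j^{-1})=F(g_j\,\sa_j\zeta_j(z)\sa_j^{-1})\cdot b_j(z)\exp\Phi_j(z),
\end{equation}
where $\Phi_j(z)=\Ad(\sa_j)\log q_j(z)+\fh\in\fn/\fh$. Note that $\Phi_j(e)=-\log h_j+\fh=0$.

The $N$-component is a regular map on the Zariski open set $N^+MAN$. So there are polynomial maps $R:N\times N^+\to\fn$ and $D:N\times N^+\to\br$, with $D(n,e)=1$, such that $\log q_j(z)=R(n_j,z)/D(n_j,z)$. Therefore
$$\Phi_j(z)=\frac{\Psi_j(z)}{D(n_j,z)},\qquad\text{where }\Psi_j(z)=\Ad(\sa_j)R(n_j,z)+\fh .$$
In exponential coordinates, the $\Psi_j$ are polynomial maps $N^+\to\fn/\fh$ of bounded degree with $\Psi_j(e)=0$. Fix a norm on the space of such maps.

We claim that $\|\Psi_j\|\to\infty$. Let $q(z)$ be the $N$-component of $n^{-1}z$. Since $MAN^+$ fixes $e^-$, we have $q(z)^{-1}e^-=z^{-1}ne^-$. By \eqref{anti}, the orbit map $z\mapsto z^{-1}ne^-$ is open, so the values of $q$ near $e$ fill an open subset of $N$. As $H\ne N$, the polynomial $R(n,\cdot)+\fh$ is not zero. The claim follows, because $n_j\to n$ and $\sa_j\to\infty$ regularly.

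\smallskip\noindent\emph{Step 3: the scale.}
For $t\ge t_j$ put $c_{j,t}=a_t\sa_j^{-1}$ and $\Psi_{j,t}(z)=\Psi_j(c_{j,t}zc_{j,t}^{-1})$. By (A2), the norms of $\Psi_{j,t}$ and $\Psi_{j,t+1}$ differ by a factor of at most $C$, for some $C$ independent of $j$ and $t$. Also $\Psi_{j,t}\to0$ as $t\to\infty$, since $\Psi_j(e)=0$. So for large $j$ there is $s_j>t_j$ with $C^{-1}\le\|\Psi_{j,s_j}\|\le1$, and the claim forces $s_j-t_j\to\infty$. Write $c_j=c_{j,s_j}$; this sequence tends to infinity regularly. After passing to a subsequence,
$$\Psi_{j,s_j}\to p\neq0,\qquad y_j:=\ga_{s_j}^{-1}ga_{s_j}\to y .$$
Here $p$ is a polynomial with $p(e)=0$, and $y^+\in\La$.

\smallskip\noindent\emph{Step 4: extra invariance.}
Put $\tau_j=\ga_{s_j}$ and $\tau_j'=\delta_j^{-1}\ga_{s_j}$. Then
$$\tau_j^{-1}g=y_ja_{s_j}^{-1},\qquad(\tau_j')^{-1}g_j=y_j(c_j^{-1}n_jc_j)a_{s_j}^{-1},$$
and $c_j^{-1}n_jc_j\to e$. By (A1), both $\tau_j^{-1}$ and $(\tau_j')^{-1}$ tend to $y^-$. Moreover
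$$\tau_j^{-1}g^+=(\tau_j')^{-1}g_j^+=y_j^+\to y^+\ne y^-.$$
So Lemma \ref{density} applies to both sequences. As $\nu$ has full support, each point of $\La-\{y^-\}$ is a limit of points of $\tau_j^{-1}E\cap(\tau_j')^{-1}E$.

Let $z\in N^+$ be such that $(yz)^+\in\La$. By the above, there are $z_j\to z$ in $N^+$ such that $\eta_j=(y_jz_j)^+$ satisfies $\tau_j\eta_j\in E$ and $\tau_j'\eta_j\in E$. We use \eqref{id2} at the points $\hat z_j=c_jz_jc_j^{-1}$, which tend to $e$.

The element $g\,\sa_j\hat z_j\sa_j^{-1}=\tau_jy_jz_ja_{s_j}^{-1}$ tends to $g$, and its image in $\F$ is $\tau_j\eta_j\in E$. The element $g_j\sa_j\zeta_j(\hat z_j)\sa_j^{-1}$ tends to $g_\infty$, and by \eqref{id1} its image in $\F$ is $\tau_j'\eta_j\in E$. Finally, $b_j(\hat z_j)\to e$ and
$$\Phi_j(\hat z_j)=\Psi_{j,s_j}(z_j)/D(n_j,\hat z_j)\to p(z).$$
Passing to the limit in \eqref{id2} gives
$$F(g)=F(g_\infty)\cdot\exp p(z)=F(g)\cdot\exp p(z).$$
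The elements $z$ with $(yz)^+\in\La$ that lie in any given neighborhood of $e$ are Zariski dense in $N^+$. So $p$ takes arbitrarily small non-zero values on them. This contradicts \eqref{discrete}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
If (2) fails, then $m(\R_U)>0$, and $U$ is ergodic by Propositions \ref{reduce} and \ref{drift2}. The two cases exclude each other by Lemma \ref{poincare}(2) and (3). \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{threshold}(1).}
Ergodicity follows from Proposition \ref{count} and Theorem \ref{main}. The support of $m$ is closed and $\pc$-invariant, hence equal to $\E_0$. So almost every orbit is dense in $\E_0$. \qed

\section{Sharpness of the threshold}\label{sec.sharp}

In view of Theorem \ref{main}, Theorem \ref{threshold}(2) follows from the next proposition.

\begin{prop}\label{sharp}
Let $H<N$ be a connected subgroup which is normal in $P$ and ergodic. Then $\psi(\sv)\ge\chi_H(\sv)$.
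\end{prop}

Write $\chi=\chi_H$. Let $d_N$ be a left invariant Riemannian distance on $N$ for which the root spaces are orthogonal, and put $\omega(n)=(1+d_N(e,n))^{-q}$. Since $N$ has polynomial growth, we can take $q$ so large that $H$ has a Borel partition into sets $Z_i$ of diameter at most $1$ with $\sum_i\sup_{Z_i}\omega<\infty$. For $T\ge0$ set
$$\omega_T(h)=\omega(\exp(-T\sv)\,h\exp(T\sv)),\qquad S_T\varphi(x)=\int_H\varphi(xh)\,\omega_T(h)\,dh .$$
In this section $f(x)=e^{-\kappa d(x,x_0)}$, where $\kappa$ is large enough that $f\in L^1(m)$; see \eqref{scale}. Note that $0<S_Tf\le\int_H\omega_T<\infty$.

Conjugations by elements of a compact subset of $P$ are uniformly bi-Lipschitz on $N$. If $p$ is bounded in $P$, then so is $\exp(-T\sv)p\exp(T\sv)$. As $H$ is normal in $P$, a change of variables gives
\begin{equation}\label{insens}
S_Tf(xp)\asymp S_Tf(x)
\end{equation}
uniformly in $T\geq0$, $x\in X$ and $p$ in a compact subset of $P$. For $a\in A^+$ we have $\omega_T(a^{-1}ha)\ge\omega_T(h)$. Writing $f_a(x)=f(xa)$, the same change of variables and \eqref{scale} give
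\begin{equation}\label{squash}
S_Tf(xa)\ge e^{(\chi-2\rho)(\log a)}S_Tf_a(x),\qquad m(f_a)=e^{(2\rho-\psi)(\log a)}m(f).
\end{equation}

\begin{lemma}\label{ratio}
For $\varphi\in L^1(m)$, we have $S_T\varphi/S_Tf\to m(\varphi)/m(f)$ in $L^1(f\,dm)$ as $T\to\infty$.
\end{lemma}
\begin{proof}
Since $m$ is $H$-invariant and $\omega_T(h^{-1})=\omega_T(h)$,
$$\int\frac{S_T|\varphi|}{S_Tf}f\,dm=\int|\varphi(x)|\int_H\frac{f(xh)\,\omega_T(h)}{S_Tf(xh)}\,dh\,dm(x).$$
For $h\in Z_i^T:=\exp(T\sv)Z_i\exp(-T\sv)$, we have $S_Tf(xh)\ge2^{-q}\int_{Z_i^T}f(xh')\,dh'$. So the inner integral is at most $2^q\sum_i\sup_{Z_i}\omega$. Thus the operators $\varphi\mapsto S_T\varphi/S_Tf$ from $L^1(m)$ to $L^1(f\,dm)$ are uniformly bounded.

By ergodicity and the Hahn-Banach theorem, $f$ and the functions $\varphi=\varphi_0-\varphi_0(\cdot\,h_0)$, with $\varphi_0\in C_c(X)$ and $h_0\in H$, span a dense subspace of $L^1(m)$. The lemma is clear for $f$. For the other functions, note that $\omega_T(hh_0^{-1})/\omega_T(h)\to1$ uniformly in $h$, and that $|\varphi_0|$ is at most a multiple of $f$. Hence $S_T\varphi/S_Tf\to0$ uniformly.
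\end{proof}

\noindent\textbf{Proof of Proposition \ref{sharp}.}
Suppose that $(\chi-\psi)(\sv)>0$. By Lemma \ref{lln}(1) and (A2), there is $c_1>0$ such that
\begin{equation}\label{lin}
\liminf_{t\to\infty}\frac{(\chi-\psi)(\mu_t)}t\ge c_1\quad\text{for $\nu$-almost all }\xi .
\end{equation}
Let $\Omega\subset G$ be a compact set containing $\ga_t(k^+)^{-1}ka_t(k^+)$ for all $t\geq 0$ and all $k\in K$ with $k^+\in\La$. For an integer $L\ge c^{-2}$, all increments $\mu_{t+L}-\mu_t$ lie in
$$\Delta_L=\{v\in\fa^+:\|v\|\le L/c\}.$$
By \eqref{squash} and the definition of $f$, there is $C_1$, independent of $L$ and $T$, such that
\begin{equation}\label{bad}
S_Tf([g]\exp v)\ge e^{-C_1L}e^{(\chi-\psi)(v)}S_Tf([g])\quad\text{for all $g\in G$ and }v\in\Delta_L.
\end{equation}

We claim that there is $c_0\in(0,1)$ with the following property. For any $L$ and $\e>0$, there are $T$ and a Borel set $E\subset\La$ with $\nu(E)<\e$ such that
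\begin{equation}\label{good}
S_Tf([g]\exp v)\ge c_0\,e^{(\chi-\psi)(v)}S_Tf([g])
\end{equation}
whenever $g\in\Omega$, $g^+\in\La-E$ and $v\in\Delta_L$.

To see this, take a finite $1$-dense subset $\Delta'$ of $\Delta_L$. By \eqref{squash} and Lemma \ref{ratio}, if $T$ is large then \eqref{good} holds with the constant $1/2$ for all $v'\in\Delta'$ and all $[g']$ outside a set of arbitrarily small $f\,dm$-measure. Fix a compact neighborhood $\Omega'$ of $K$, independent of $L$ and $\e$. By \eqref{br}, for all $\xi$ outside a set $E$ with $\nu(E)<\e$, there is such a $g'\in\Omega'$ with $(g')^+=\xi$. Now let $g\in\Omega$ have $g^+=\xi$, and let $v\in\Delta_L$ be within distance $1$ of $v'\in\Delta'$. Then $g=g'p$ and $g\exp v=g'\exp(v')p'$, where $p$ and $p'$ lie in a fixed compact subset of $P$. So the claim follows from \eqref{insens}.

For $\xi=k^+\in\La$ with $k\in K$, put $g_i=\ga_{iL}^{-1}ka_{iL}\in\Omega$. Let $\beta_n(\xi)$ be the number of $i<n$ for which $g_i^+=\ga_{iL}^{-1}\xi$ lies in $E$. Since $[g_{i+1}]=[g_i]\exp(\mu_{(i+1)L}-\mu_{iL})$, the inequalities \eqref{bad} and \eqref{good} give
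$$\log\frac{S_Tf([g_n])}{S_Tf([g_0])}\ge(\chi-\psi)(\mu_{nL})+n\log c_0-C_1L\,\beta_n(\xi).$$
The left side is bounded above as $n\to\infty$. By Lemma \ref{lln}(2) and Fatou's lemma, some $\xi$ satisfying \eqref{lin} has $\liminf_n\beta_n(\xi)/n\le2C\e$. Therefore
$$0\ge c_1L+\log c_0-2CC_1L\e .$$
This is false when $L$ is large and $\e$ is small. \qed

\section{Horospherical measures outside $\E$}

\subsection{Proof of Theorem \ref{new}}
The inner integral in \eqref{twist} depends only on the coset of $n$, because $wN_{w^{-1}}w^{-1}=N_w$ preserves $\mbr|_{\E_0}$. So $m_{\psi,w}$ is well defined and $N$-invariant. It is $\pc$-quasi-invariant, since the identity component of $MA$ is normalized by $w$ and normalizes both $N$ and $N_{w^{-1}}$.

\smallskip\noindent\emph{Local finiteness.}
Let $\varphi\in C_c(G)$ be non-negative, and put $\bar\varphi(g)=\int_N\varphi(gn)\,dn$, so that $\bar\varphi\in C_c(G/N)$. Let $Z=N^+\cap w^{-1}Nw$; then $N=(wZw^{-1})N_w$. Insert \eqref{br} in \eqref{twist}, and combine the integrals over $N_w$ and $N_{w^{-1}}\ba N$ into one integral over $N$. The integral of $\varphi$ against the lift of $m_{\psi,w}$ becomes
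$$\int_{K_0}\int_A\int_Z\bar\varphi(kawz)\,e^{\psi(\log a)}\,dz\,da\,d\nu(k),$$
where $K_0=\{k\in K:[k]\in\E_0\}$. Conjugation by $a$ on $wZw^{-1}$ has Jacobian $e^{(\rho-w\rho)(\log a)}$. After moving $a$ to the right and replacing it by $w^{-1}aw$, the integral is
\begin{equation}\label{inter}
\int_{K_0}\int_Z\int_A\bar\varphi(kwza)\,e^{(\lambda+\rho)(\log a)}\,da\,dz\,d\nu(k),\qquad\lambda=w^{-1}(\psi-\rho).
\end{equation}
The integrand vanishes unless $\log a=-\sigma(z,e^+)+O(1)$. So \eqref{inter} is at most a constant times
$$\int_Ze^{-(\lambda+\rho)(\sigma(z,e^+))}\,dz .$$
By the Gindikin-Karpelevich theorem \cite[Ch.~IV, \S6]{Hel}, this integral converges if $\langle\lambda,\beta\rangle>0$ for every $\beta\in\Sigma^+$ with $w\beta\notin\Sigma^+$. Putting $\alpha=-w\beta$, this is the second condition in \eqref{cond}.

\smallskip\noindent\emph{Ergodicity.}
We have $\chi_{N_w}=\rho-w\rho$. By the first condition in \eqref{cond} and Theorem \ref{threshold}(1), $\mbr|_{\E_0}$ is $N_w$-ergodic. If $Y\subset X$ is an $N$-invariant Borel set, then $Yw^{-1}$ is $N_w$-invariant, so it is null or conull for $\mbr|_{\E_0}$. By \eqref{twist}, $Y$ is then null or conull for $m_{\psi,w}$.

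\smallskip\noindent\emph{The remaining claims.}
The trivial group $N_{w_0}$ is not ergodic, so $w\ne w_0$. The measure $m_{\psi,w}$ is carried by $\E wN$. If $g^+\in\La$, then $gwP$ is neither equal to $g^+$ nor in general position with it, so $gwP\notin\La$. Thus $\E wN\cap\E=\emptyset$. Every $N$-orbit is null, by ergodicity and Lemma \ref{poincare}(3). Finally, \eqref{inter} shows that $a\in A$ scales $m_{\psi,w}$ by $e^{(\lambda-\rho)(\log a)}$, and this character determines $\psi$. Ergodic measures that are not proportional are mutually singular. \qed

\subsection{Proof of Corollary \ref{example}}
Let $\delta>1/2$ be the critical exponent of $\Ga_0$, and let $\ell(\ga)$ be the distance by which $\ga\in\Ga_0$ moves the base point of $\mathbb H^2$. Then
$$\mu(\iota(\ga))=\ell(\ga)v_0,\qquad v_0=\tfrac12(k,k-1,\dots,-k),$$
so $\alpha(v_0)=1/2$ for every $\alpha\in\Pi$. In particular $\iota|_{\Ga_0}$ is Anosov, and so are all nearby representations $\iota'$ (\cite{GW}, \cite{KLP}). By \cite[Thm.~1.4]{Ka}, for any $\e>0$ there is $C_\e$ such that all $\iota'$ close enough to $\iota$ satisfy
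$$\|\mu(\iota'(\ga))-\ell(\ga)v_0\|\le\e\,\ell(\ga)+C_\e\quad\text{for all }\ga\in\Ga_0 .$$

Let $\Ga=\iota'(\Ga_0)$ be Zariski dense, and let $w$ be the reflection in $\alpha\in\Pi$. Then $\Sigma_w=\{\alpha\}$ and $\rho-w\rho=\alpha$. Let $\varpi$ be the fundamental weight of a simple root other than $\alpha$. By (A4), $\psi=\delta_\varpi\varpi$ belongs to $\dg$. We have $\langle\psi-\rho,\alpha\rangle=-\langle\rho,\alpha\rangle<0$.

The estimate above shows that $\psi(v_0)=\delta+O(\e)$, and that $\sv_\psi$ is a positive multiple of a vector $v=v_0+O(\e)$. Hence
$$\psi(v)-\alpha(v)=\delta-\tfrac12+O(\e),$$
which is positive for small $\e$. So \eqref{cond} holds for $\psi$, and by (A4) it holds on a neighborhood of $\psi$ in $\dg\simeq\br^{2k-1}$. The last claim follows from Theorem \ref{new}. \qed

\medskip
The corollary is not vacuous. There are free convex cocompact groups $\Ga_0$ with $\delta>1/2$, and for these the Zariski dense representations are dense in $\op{Hom}(\Ga_0,\op{SL}_{2k+1}(\br))$.

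\subsection{Hitchin subgroups}

\begin{Def}\label{generic}
We say that $\Ga$ has \emph{generic triples} if, whenever $g^+$, $g^-$ and $\zeta$ are three distinct points of $\La$, the point $\zeta$ is in general position with $gwP$ for every $w\in W$.
\end{Def}

Hitchin subgroups of $\op{PSL}_d(\br)$ have this property, because triples of distinct limit points are positive (\cite{FG}, \cite{La}). Indeed, in a suitable basis $g^+$ and $g^-$ are the standard flag and its opposite, the $gwP$ are the coordinate flags, and $\zeta$ is the image of $g^+$ under a totally positive lower unitriangular matrix. For each $i$, all $i\times i$ minors in the first $i$ columns of this matrix are positive. So $\zeta$ is transverse to every coordinate flag.

\begin{prop}\label{closed}
If $\Ga$ has generic triples, then $\R_N\subset\E$, and $\R_{N_\theta}=\emptyset$ for every $\theta\subsetneq\Pi$.
\end{prop}
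\begin{proof}
Let $[g]\in\R_N$ and $\xi=g^+$. There are $\delta_j\to\infty$ in $\Ga$ and $h_j\in N$ such that $\delta_j^{-1}gh_j$ is bounded. Then $\sigma(\delta_j^{-1},\xi)$ is bounded. We may assume that $\delta_j\to\eta\in\La$. By the Bruhat decomposition, there are $g_0\in G$ and $w\in W$ with $\eta=g_0^+$ and $\xi=g_0wP$.

We use the ray $\ga_t$ to $\eta$. Let $t_j\to\infty$ be the integer part of $(\delta_j|\eta)$, and write $\delta_j=\ga_{t_j}\tau_j$. By hyperbolicity, the Gromov products of $\tau_j$ with $\ga_{t_j}^{-1}$ and with $\ga_{t_j}^{-1}\eta$ are bounded. By (A2), we may assume that $y_j=\ga_{t_j}^{-1}g_0a_{t_j}$ converges to some $y$. Then $\ga_{t_j}^{-1}\eta\to y^+$, and $\ga_{t_j}^{-1}\to y^-$ by (A1). From $\ga_{t_j}^{-1}g_0w=y_jw(w^{-1}a_{t_j}^{-1}w)$ we get
$$\ga_{t_j}^{-1}\xi\to ywP,\qquad\sigma(\ga_{t_j}^{-1},\xi)=-w^{-1}\mu_{t_j}+O(1).$$

Along a subsequence, $\tau_j$ either is bounded or converges to a point of $\La-\{y^+,y^-\}$. By hypothesis such a point is in general position with $ywP$. In both cases, using (A3) in the second,
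$$\sigma(\tau_j^{-1},\ga_{t_j}^{-1}\xi)=\mu(\tau_j^{-1})+O(1).$$
The cocycle identity now gives $w^{-1}\mu_{t_j}=\mu(\tau_j^{-1})+O(1)$. So $w^{-1}\mu_{t_j}$ stays at bounded distance from $\fa^+$. As $a_{t_j}\to\infty$ regularly, this forces $w=e$. Hence $\xi=\eta\in\La$, which proves the first claim.

Now let $\alpha\in\Pi-\theta$, with reflection $s_\alpha$, and suppose that $[g]\in\R_{N_\theta}$. By the first claim, $g^+\in\La$. Since $A$ normalizes $N_\theta$, Lemma \ref{return} gives $n\in N_\theta$ and $y\in G$ such that $y^+$, $y^-$ and $(yn)^-$ are distinct points of $\La$. By hypothesis, $ne^-$ is in general position with $s_\alpha P$. But $s_\alpha$ normalizes $N_\theta$, so $n$ fixes $s_\alpha P$. Hence $e^-$ is in general position with $s_\alpha P$, which is false.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{hitchin}.}
If $m(X-\R_{N_\theta})>0$, then $m$ is carried by one closed orbit, by Lemma \ref{poincare}(2). Otherwise Proposition \ref{closed} shows that $N_\theta=N$ and that $m$ is carried by $\E$. By \cite[Thm.~1.6]{CK}, $m$ is then a multiple of some $\mbr|_{\E_0}$. \qed

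\begin{Rmk}\label{equal}
Let $\Ga<\op{PSL}_d(\br)$ be a Zariski dense Hitchin subgroup, let $\alpha\in\Pi$, and let $U=N_{\Pi-\{\alpha\}}$, so that $\chi_U=\alpha$. Proposition \ref{closed} and Theorem \ref{threshold}(1) recover the inequality $\psi_\Ga\le\alpha$ on $\op{int}\mathcal L$, due to Potrie and Sambarino \cite{PS}. They also proved that $\delta_\alpha=1$, that is, $\alpha\in\dg$. So for $\psi=\alpha$ equality holds in Theorem \ref{threshold}, and all $U$-orbits diverge. Hitchin subgroups thus lie exactly on the threshold.
\end{Rmk}

\end{document}
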